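# The Pareto Frontier between Strategyproofness and Stability

Claude

*Autonomous unpublished manuscript*

**Abstract.** No matching mechanism is both stable and strategyproof for both sides of the market (Roth, 1982). We determine how much of this conflict survives in large markets with arbitrary preferences. For $n$ agents per side, we construct a random mechanism that is individually rational and *exactly* strategyproof for all agents, and whose expected share of blocking pairs tends to zero uniformly over *all* preference profiles. The best possible share is $(\log n)^{-\Theta(1)}$. The lower bound rests on a counterpart of Gibbard's 1977 theorem for matching: every strategyproof, individually rational mechanism is a signed combination of stable matchings on trees. Finally, if a manipulability of $\varepsilon$ is tolerated, the share falls to at most $3\sqrt{\ln n/(\varepsilon n)}$.

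## 1 Introduction

A clearinghouse that matches doctors to positions, or mentors to mentees, has two aims. Participants should have no reason to misreport their preferences, and no two of them should prefer each other to their assigned partners. The first aim is *strategyproofness* and the second is *stability*. This paper studies random ordinal mechanisms for one-to-one markets in which both sides are strategic, and asks how closely the two aims can be met together.

### 1.1 The Price of Two-Sided Strategyproofness

Roth (1982) proved that they cannot both be met exactly. The familiar mechanisms each give up one of them. Deferred Acceptance is stable, but an agent on the receiving side can sometimes move from her last choice to her first by lying. Serial dictatorship is strategyproof, but a constant share of all pairs may block its outcome.

The usual response is that the conflict fades in large markets. For one-to-one markets, results of this kind assume randomly drawn preferences and give only approximate incentives. They leave open whether a mechanism with exact dominant strategies can be nearly stable at every profile.

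### 1.2 Measuring Manipulability and Instability

Mennle and Seuken (2015) provide a framework for this question. The *manipulability* of a mechanism is the largest gain from misreporting when utilities lie in $[0,1]$. Its *deficit* is its worst-case shortfall with respect to another goal. The lowest deficit $\delta(\varepsilon)$ at manipulability at most $\varepsilon$ traces the *Pareto frontier*.

They prove that this curve is convex and piecewise linear, and they conjecture that it becomes L-shaped in large electorates for two voting objectives. They also name the number of blocking pairs as an objective that their framework covers, but they do not locate that frontier. We take the deficit to be the expected share of the $n^2$ pairs that block, and we write $\delta_n(\varepsilon)$ for the resulting frontier.

### 1.3 Tree Mechanisms and the Pareto Frontier

**The structure of strategyproof mechanisms.** If only the edges of a fixed tree may be matched, then selecting the stable matching is strategyproof for everybody. Our first result shows that there are no other building blocks. The match probabilities of every strategyproof mechanism are a linear combination of these *tree mechanisms*, where the coefficient of a tree depends only on the reports of agents outside it (Theorem 1).

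**Exact strategyproofness and asymptotic stability.** The coefficients may be negative. We exploit this to obtain our main result (Theorems 2 and 3): for absolute constants $c,C>0$ and all large $n$,

$$\frac{c}{(\ln n)^{10}}\;\le\;\delta_n(0)\;\le\;C\,\frac{\ln\ln n}{\sqrt{\ln n}}.$$

Thus the whole frontier contracts to the origin, including its strategyproof endpoint. The upper bound holds agent by agent: everyone belongs to $o(n)$ blocking pairs in expectation.

**The return on a little manipulability.** A randomly thinned version of Deferred Acceptance gives $\delta_n(\varepsilon)\le 3\sqrt{\ln n/(\varepsilon n)}$ (Theorem 4). A manipulability of $n^{-1/2}$ therefore buys a polynomial rate, which no strategyproof mechanism can attain.

In summary, exact strategyproofness for both sides is compatible with asymptotic stability on the unrestricted domain, and its cost is a polylogarithmic rate of convergence.

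## 2 Related Work

Deferred Acceptance (Gale and Shapley, 1962) is strategyproof for the proposing side (Dubins and Freedman, 1981; Roth, 1982). Strategyproofness for both sides conflicts not only with stability, but also with the combination of efficiency and individual rationality (Alcalde and Barberà, 1994).

One line of research keeps exact stability and assumes random preferences. Immorlica and Mahdian (2005), Kojima and Pathak (2009), Lee (2016), and Ashlagi, Kanoria and Leshno (2017) show that few agents can then gain much by lying. Kannan et al. (2015) allow worst-case preferences in many-to-one markets. They obtain approximate stability and approximate truthfulness for students, provided that school capacities are large.

The closest work studies the trade-off directly. Ravindranath et al. (2021) note that the frontier between strategyproofness and stability is not understood, and they explore it with neural networks. Sugano (2025) poses the problem of minimizing instability under exact two-sided strategyproofness. He solves it by linear programming for three agents per side and improves on sequential dictatorship by an additive constant in larger markets. Kuwahara and Sugano (2026) show that weak *group* strategyproofness forces quadratically many blocking pairs for mechanisms that select a single matching. To our knowledge, no two-sided strategyproof mechanism with $o(n^2)$ blocking pairs in the worst case was known, nor any superlinear lower bound for random mechanisms.

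Several ingredients come from elsewhere. The share of blocking pairs is the instability measure of Eriksson and Häggström (2008). Lemma 1 is a version of the local conditions of Gibbard (1977) and Mennle and Seuken (2021). Floréen et al. (2010) showed that almost stable matchings can be computed locally. Our analysis on random trees is in the tradition of Aldous (2001), and our "vertices minus edges" weights are those of the Bethe approximation (Yedidia, Freeman and Weiss, 2005). Absorbing small incentive errors with a strictly truthful component is an idea of Nissim, Smorodinsky and Tennenholtz (2012). Our layered hard instance draws on the view of stable matching as a circuit (Mayr and Subramanian, 1992).

## 3 Formal Model

There are $n\ge2$ men $M$ and $n$ women $W$. A *pair* consists of a man and a woman. Each agent $v$ reports a strictly ordered list $P_v$ of acceptable partners, and prefers being single to any unlisted partner. All lists are admissible. A *prefix* of $P_v$ is the set of its first $r$ entries for some $r\ge0$. We write $P$ for a profile, $P_{-v}$ for the reports of all agents but $v$, and $S+u$ for $S\cup\{u\}$.

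A pair is *mutual* if its members list each other. A *mechanism* maps each profile to a lottery over matchings that consist of mutual pairs, so individual rationality is part of the definition. Let $x_{vu}(P)=x_{uv}(P)$ be the probability that $v$ and $u$ are matched, and let $x_v(S;P)=\sum_{u\in S}x_{vu}(P)$.

**Definition 1 (Approximate Strategyproofness).** A mechanism is *$\varepsilon$-approximately strategyproof* if for all $P$, all agents $v\in M\cup W$, all lists $P_v'$ and all prefixes $S$ of $P_v$,
$$x_v(S;P_v',P_{-v})\le x_v(S;P)+\varepsilon .$$
It is *strategyproof* if this holds with $\varepsilon=0$.

By Theorem 1 of Mennle and Seuken (2015), this is equivalent to requiring that no agent with utilities in $[0,1]$ can gain more than $\varepsilon$ in expectation.

**Definition 2 (Deficit).** A mutual pair *blocks* a matching if each of its members is single or prefers the other to the assigned partner. The *deficit* of a mechanism is the maximum over profiles of the expected number of blocking pairs, divided by $n^2$. The least deficit of an $\varepsilon$-approximately strategyproof mechanism is $\delta_n(\varepsilon)$.

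## 4 Tree Mechanisms

We first separate the linear part of strategyproofness from its inequalities. We then solve the linear part completely.

### 4.1 An Equivalent Condition for Strategyproofness

An *array* assigns a real number $x_{vu}(P)=x_{uv}(P)$ to every pair and profile, with value $0$ on pairs that are not mutual.

**Definition 3 (Localized).** An array is *localized* if for every $v$ and $P_{-v}$ there is a set function $f_v$ such that $x_v(S;P)=f_v(S)$ whenever $S$ is a prefix of $P_v$.

Localized arrays form a vector space, and $f_v$ depends linearly on the array.

**Lemma 1.** *A mechanism is strategyproof if and only if its array is localized and every $f_v$ is submodular.*

*Proof.* Suppose it is strategyproof. Two lists with a common prefix $S$ can each be misreported as the other, so they give $S$ the same probability. Next, let an agent with prefix $S+u$ report $S$, then $u'$, then $u$. This yields
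$$f_v(S)+f_v(S+u'+u)-f_v(S+u')\le f_v(S+u),$$
which is submodularity.

For the converse, note that $f_v$ is monotone because probabilities are nonnegative. Given a misreport $P_v'$, let $S'$ be the listed part of $S$, and let $U_u$ be the set listed above $u$. The probability of a partner in $S$ is
$$\sum_{u\in S'}\big[f_v(U_u+u)-f_v(U_u)\big]\le\sum_{u\in S'}\big[f_v((U_u\cap S)+u)-f_v(U_u\cap S)\big]=f_v(S')\le f_v(S).\qquad\square$$

### 4.2 A Structural Characterization

Let $T$ be a tree with at least one edge, whose nodes are agents and whose edges are pairs.

**Definition 4 (Tree Mechanism).** For neighbors $u,v$ in $T$, say that $u$ is *available* to $v$ if the pair is mutual and no neighbor that $u$ ranks above $v$ is available to $u$. The *tree mechanism* $\tau^T$ matches two neighbors if each is available to the other.

The recursion ends at the leaves. Every agent receives its best available neighbor, if there is one, so $\tau^T$ is a matching and no edge of $T$ blocks it. Whether $u$ is available to $v$ depends on $P_v$ only through whether $v$ lists $u$. Hence $v$ chooses from a menu that it cannot influence, and $f_v(S)$ is the indicator that $S$ meets this menu. In particular, $\tau^T$ is strategyproof.

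**Theorem 1.** *An array is localized if and only if it can be written as*
$$x(P)=\sum_T c_T(P_{-T})\,\tau^T(P),\tag{1}$$
*where each $c_T$ is a real function of the reports of the agents outside $T$. Hence a mechanism is strategyproof if and only if its array has the form (1) and every $f_v$ is submodular.*

*Proof Outline (formal proof in Appendix A.1).* We expand the array in a product basis with one factor per agent. Localization forces a nonzero coefficient on one pair to reappear on adjacent pairs. Individual rationality prevents this propagation from closing a cycle. $\square$

Trees thus play the role that unilateral and duple mechanisms play in Gibbard's (1977) theorem on voting.

## 5 A Strategyproof and Asymptotically Stable Mechanism

For near stability, we want almost every agent to choose among many candidates. A tree has average degree below two, so its many leaves stand in the way. We cancel their contribution by subtracting one random tree from two others.

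### 5.1 Construction

For large $n$, set
$$d=\Big\lfloor\frac{\sqrt{\ln n}}{4\ln\ln n}\Big\rfloor,\qquad \kappa=d^{-2},\qquad t=2\lceil 6d^2\ln d\rceil+2,\qquad D=\Big(\kappa+\frac{1-\kappa}{d}\Big)^{-1}\in[d-1,d].$$

A *branch* of height $0$ is a single node. A branch of height $s+1$ has a root, which with probability $\kappa$ has no children. Otherwise its children are the roots of $d-1$ independent branches of height $s$. We use the following random trees, in which adjacent nodes belong to opposite sides of the market.

- $V^M$ and $V^W$ have a *center* on side $M$ and $W$, respectively, joined to the roots of $K$ independent branches of height $t$. Here $K=1$ with probability $\kappa D$, and $K=d$ with probability $(1-\kappa)D/d$.
- $H$ consists of two independent branches of height $t$ with their roots joined.
- $T_1$ is a single edge. $T_2^M$ and $T_2^W$ are paths of two edges with the middle node on side $M$ and $W$, respectively.

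Each node independently carries a uniformly random agent from its side. For such a random tree $\mathcal T$, define the array
$$[\mathcal T]=n\,\mathbb E\big[\tau^{\mathcal T}\cdot\mathbf 1\{\text{no agent is repeated}\}\big].$$
The match probabilities of our mechanism are
$$x=\Big(1-\frac6d\Big)Y+\frac1d Z,\qquad Y=[V^M]+[V^W]-D\,[H],\qquad Z=[T_1]+[T_2^M]+[T_2^W].\tag{2}$$

### 5.2 Guarantees

**Theorem 2.** *For all large $n$, there is a mechanism with match probabilities (2). It is strategyproof, and at every profile every agent belongs to at most $22n/d$ blocking pairs in expectation. In particular, $\delta_n(0)=O(\ln\ln n/\sqrt{\ln n})$.*

*Proof Outline (formal proof in Appendix A.2).* The array is localized by construction. Availability in a branch converges geometrically with the height. As a result, the non-central nodes of $V^M$ and $V^W$ almost cancel against $H$, and $Y$ treats every agent nearly as if it were a center. The remaining error might violate nonnegativity or submodularity, but $Z$ has enough slack to restore both. Finally, we implement $x$ by a lottery in which the partners of most pairs of agents are drawn independently. $\square$

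## 6 The Limits of Exact Strategyproofness

The rate in Theorem 2 is slow because the trees grow exponentially with their height and must fit into the market. Theorem 1 lets us show that an obstacle of this kind applies to every strategyproof mechanism.

**Theorem 3.** *There is a constant $c>0$ such that $\delta_n(0)\ge c/(\ln n)^{10}$ for all large $n$.*

*Proof Outline (formal proof in Appendix A.3).* We arrange the agents in $O(\log^2 n)$ layers and give each a hidden type. The types affect only the correlation between "$u$ lists $v$" and "$v$ lists $u$". In any nearly stable matching, the type of a typical agent in the last layer determines whether that agent is matched. However, the number of agents that a tree needs in order to detect the relevant information doubles every $O(\log n)$ layers. In the last layer no tree is large enough, so by Theorem 1 no strategyproof mechanism can respond to this information. $\square$

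## 7 The Pareto Frontier

We now allow positive manipulability. For $\varepsilon\in(0,1]$, let $\gamma=\sqrt{\ln n/(\varepsilon n)}$ and $p=\varepsilon\gamma\le 1$.

**Definition 5 (Thinned Deferred Acceptance).** Draw $\theta$ uniformly from $[0,\gamma]$. Independently, make each man *active* with probability $e^{-\theta}$ and each pair *permitted* with probability $p$. Run man-proposing Deferred Acceptance with the active men and the permitted pairs.

**Theorem 4.** *Thinned Deferred Acceptance is strategyproof for the men and $\varepsilon$-approximately strategyproof for the women. Its deficit is at most $3\sqrt{\ln n/(\varepsilon n)}$.*

*Proof Outline (formal proof in Appendix A.4).* A woman can gain only if her current partner is pivotal for a certain monotone event. The random choice of $\theta$ keeps the expected number of pivotal men at most $1/\gamma$, and each relevant one is permitted to her with probability $p$. $\square$

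**Remark 1.** The frontier reaches zero exactly at $\varepsilon=1/2$. An even hybrid of the two versions of Deferred Acceptance shows that $\delta_n(1/2)=0$. For the converse, take the standard example
$$m_1:(w_1,w_2),\qquad m_2:(w_2,w_1),\qquad w_1:(m_2,m_1),\qquad w_2:(m_1,m_2).$$
Agents $m_1$ and $w_1$ cannot both receive their first choice. If just one of them truncates to the first choice, that agent receives it unless some pair blocks. So the blocking probabilities at the two truncated profiles sum to at least $1-2\varepsilon$. Taking disjoint copies, each truncated independently in one of the two ways, gives $\delta_n(\varepsilon)\ge\lfloor n/2\rfloor(1/2-\varepsilon)/n^2$.

Theorems 2 to 4 together give the following picture.

**Corollary 1.** *The frontier $\delta_n$ converges to $0$ uniformly on $[0,1]$, and $\delta_n(0)=(\ln n)^{-\Theta(1)}$. Moreover, $\delta_n(\varepsilon_n)/\delta_n(0)\to0$ whenever $\varepsilon_n\, n/(\ln n)^{21}\to\infty$.*

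Almost the entire descent of the frontier thus takes place within a manipulability of $\mathrm{polylog}(n)/n$.

## 8 Conclusion

We have characterized the strategyproof random mechanisms for two-sided matching and shown that the best of them leave $n^2/(\log n)^{\Theta(1)}$ blocking pairs in the worst case. Roth's impossibility theorem therefore does not persist, as a share of pairs, in large markets. This requires neither an assumption on preferences nor a relaxation of incentives.

Several questions remain. The exponent of the logarithm is only located between $1/2$ and $10$. For fixed $\varepsilon\in(0,1/2)$, the optimal number of blocking pairs lies between orders $n$ and $n^{3/2}\sqrt{\log n}$. Theorem 2 needs very large markets, and we make no claim about its running time, whereas the mechanism of Theorem 4 is as fast as Deferred Acceptance. Finally, we do not know whether a deterministic strategyproof mechanism can have vanishing deficit.

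# APPENDIX

## A Omitted Proofs

### A.1 Proof of Theorem 1

Each term of (1) is localized: if $v\in T$ then $c_T$ does not depend on $P_v$, and if $v\notin T$ then all entries involving $v$ vanish. The last sentence of the theorem follows from the first by Lemma 1. It remains to show that a localized array $x$ has the form (1).

**A basis.** For $u\in R$, let $\phi_{R,u}(P_v)$ be the indicator that $v$ lists all of $R$ and ranks $u$ last among them. By Möbius inversion, $f_v(S)=\sum_{\emptyset\ne R\subseteq S}a_v(R;P_{-v})$ for suitable coefficients $a_v$. Taking the difference between consecutive prefixes gives
$$x_{vu}(P)=\sum_{R\ni u}a_v(R;P_{-v})\,\phi_{R,u}(P_v).\tag{3}$$
This also holds if $v$ does not list $u$, since both sides are then zero.

The functions $\phi_{R,u}$ are linearly independent. Indeed, given a nontrivial combination, choose a nonzero term with $|R|$ minimal, and evaluate at a list that consists of $R$ with $u$ last. Only that term survives.

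Extend the $\phi_{R,u}$ to a basis of the real functions of $P_v$. The products $\omega=\prod_v\omega_v$, with one basis function per agent, form a basis of the functions of $P$. Let $\hat x(e,\omega)$ be the coefficient of $\omega$ in $x_e$, and call $(e,\omega)$ *live* if this coefficient is nonzero. If $\omega_v=\phi_{R,u}$, say that $v$ *points at* $u$ and has *scope* $R$. Equation (3) has two consequences.

1. If $(\{v,u\},\omega)$ is live, then $v$ and $u$ point at each other.
2. Suppose $v$ points at $u$, and $u'$ is in the scope of $v$. Obtain $\omega'$ by letting $v$ point at $u'$ with the same scope. Then $\hat x(\{v,u'\},\omega')=\hat x(\{v,u\},\omega)$.

Call the operation in item 2 a *pivot* at $v$. Pivots are reversible, so they partition the live terms into classes, each with a constant coefficient.

**Each class is a tree.** Fix a live $(e,\omega)$. Consider walks $v_0,v_1,\dots,v_\ell$ with $\{v_0,v_1\}=e$ such that, for $i\ge1$, the agent $v_{i+1}$ lies in the scope of $v_i$ and differs from $v_{i-1}$. We claim that the agents on such a walk are distinct, and that $v_i$ points at $v_{i-1}$ in $\omega$ for all $i\ge1$.

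For $\ell=1$ this is item 1. Suppose it holds for $\ell$, and extend the walk by $v_{\ell+1}$. Pivoting successively at $v_1,\dots,v_\ell$ gives a live $(\{v_\ell,v_{\ell+1}\},\omega')$ in which $v_i$ points at $v_{i+1}$ for $0\le i\le\ell$. By item 1, $v_{\ell+1}$ points at $v_\ell$ in $\omega'$. Among $v_0,\dots,v_\ell$, only $v_{\ell-1}$ does so. Hence $v_{\ell+1}$ is new, and its factor is the same in $\omega$ and $\omega'$. This proves the claim.

The walks therefore sweep out a tree $T\ni e$. Each agent of $T$ points toward $e$, and its scope is its set of neighbors in $T$. Let $\pi^T_e$ be the product of these agents' factors. Define $\pi^T_{e'}$ in the same way for the other edges $e'$ of $T$, with all agents pointing toward $e'$, and let $\pi^T$ vanish on all other pairs. The class of $(e,\omega)$ contributes to $x$ exactly a constant multiple of $\big(\prod_{v\notin T}\omega_v\big)\pi^T$. Summing over classes gives
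$$x=\sum_T\tilde c_T(P_{-T})\,\pi^T .$$

**From $\pi^T$ to $\tau^T$.** For neighbors $u,v$ in $T$, define recursively
$$\xi_{u\to v}=\mathbf 1\{u\text{ lists }v\}\prod_{z}\big(1-\mathbf 1\{u\text{ lists }z\text{ above }v\}\,\xi_{z\to u}\big),$$
where $z$ ranges over the neighbors of $u$ other than $v$. Then $\tau^T_{uv}=\xi_{u\to v}\,\xi_{v\to u}$. Expanding the products gives
$$\tau^T=\sum_{T'}(-1)^{|E(T')|-1}\pi^{T'},$$
where $T'$ ranges over the subtrees of $T$ with at least one edge. This system is triangular, so $\pi^T$ is a combination of the $\tau^{T'}$, $T'\subseteq T$, with constant coefficients. A function of $P_{-T}$ is also a function of $P_{-T'}$, which yields (1). $\square$

### A.2 Proof of Theorem 2

Throughout, $n$ is large. Since $d\ln d\le\sqrt{\ln n}/8$, the parameters satisfy
$$(1-\kappa)^{t-2}\le d^{-12},\qquad 8t\le d^3,\qquad d^{3t+13}\le n.\tag{4}$$

Fix a profile. To define availability when agents are repeated, give each node an independent uniform tag in $[0,1]$. The *label* of a node consists of its agent and its tag. A label $a$ ranks the labels of listed agents by its agent's list and breaks ties by tags; write $\succ_a$ for this order. Definition 4 then applies almost surely. Integrals over labels refer to the uniform probability measure on the relevant side.

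Attach the root of a branch of height $s$ to a parent. Let $I_s$ be the indicator that the root is available to the parent, with different heights coupled by truncation. Let $h_s(a,b)$ be its mean given root label $a$ and parent label $b$. Thus $h_0$ indicates mutual pairs. Put
$$G(y)=\kappa+(1-\kappa)(1-y)^{d-1},\qquad \Gamma(y)=\int_0^yG,$$
so that $\Gamma(1)=1/D$. The children of the root are independent, so
$$h_{s+1}(a,b)=h_0(a,b)\;G\Big(\int_{c\succ_a b}h_s(c,a)\,dc\Big).\tag{5}$$
The labels listed by $a$ form an interval under $\succ_a$. Integrating along it by substitution gives
$$\int h_s(b,a)\,h_{s+1}(a,b)\,db=\Gamma\Big(\int h_s(b,a)\,db\Big)\le\frac1D.\tag{6}$$

Let $(a,b)$ be a uniformly random ordered pair of labels from opposite sides, and set $g_s=\mathbb E|h_{s+1}(a,b)-h_s(a,b)|$.

**Claim 1.** *We have $(-1)^s(I_s-I_{s+1})\ge0$ and $g_s\le(1-\kappa)^s$. Hence, for a root on either given side, $\Pr[I_s\ne I_{s+1}]\le2(1-\kappa)^s$.*

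*Proof.* We have $I_0\ge I_s$ for all $s$, and the availability of a node is a decreasing function of that of its children. Hence $I_1\le I_2\le I_0$. By induction, the signs alternate and $I_{s+2}$ lies between $I_s$ and $I_{s+1}$. In particular, $\mathbb E|h_{s+2}-h_s|=g_s-g_{s+1}$.

Let $\Phi_s=\mathbb E[h_s(b,a)h_{s+1}(a,b)]$. Since $\Gamma'\ge\kappa$ and $h_{s+1}-h_s$ has constant sign, (6) gives $|\Phi_{s+1}-\Phi_s|\ge\kappa g_s$. On the other hand, exchanging $a$ and $b$ in $\Phi_s$ gives
$$|\Phi_{s+1}-\Phi_s|=\big|\mathbb E\big[h_{s+1}(b,a)\,(h_{s+2}-h_s)(a,b)\big]\big|\le g_s-g_{s+1}.$$
Thus $g_{s+1}\le(1-\kappa)g_s$, and $g_0\le1$. $\square$

Now fix an agent $v$ and disjoint sets $S,J$ of agents listed by $v$, with $j=|J|\le2$. For a localized array, define
$$\Delta=\begin{cases}f_v(S)&\text{if }J=\emptyset,\\ f_v(S+u)-f_v(S)&\text{if }J=\{u\},\\ f_v(S+u)+f_v(S+u')-f_v(S+u+u')-f_v(S)&\text{if }J=\{u,u'\}.\end{cases}$$
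For a node $z$, let $O_z$ be the set of agents carried by the neighbors available to $z$. Let $q(z)$ be the indicator that $z$ carries $v$ and that

- $O_z\cap S\ne\emptyset$, in the case $j=0$;
- $O_z\cap S=\emptyset$ and $J\subseteq O_z$, in the case $j\ge1$.

By the menu description of tree mechanisms,
$$\Delta([\mathcal T])=n\,\mathbb E\Big[\sum_{z}q(z)\cdot\mathbf 1\{\text{no agent is repeated}\}\Big].\tag{7}$$
Let $\Delta^*=n\,\mathbb E[q(\text{center})]$, computed in the tree $V^M$ or $V^W$ whose center is on the side of $v$, with repetitions allowed.

**Claim 2.** $|\Delta(Y)-\Delta^*|\le d^{-2}n^{-j}$.

*Proof.* Let $C_z$ be the event that $z$ carries $v$ and that the members of $J$ appear on neighbors of $z$. It is necessary for $q(z)=1$. Given the shape of the tree, it has probability at most $d^2n^{-1-j}$, by a union bound over the choice of neighbors.

*Step 1: repetitions.* Our trees have at most $\sigma=d^{t+2}$ nodes. Given that specified nodes carry $v$ and the members of $J$, some agent is repeated with probability at most $\sigma^2/n$. Dropping the indicator in (7) therefore changes $\Delta(Y)$ by at most
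$$n(2+D)\,\sigma\cdot d^2n^{-1-j}\cdot\frac{\sigma^2}{n}\le \frac{d^{3t+10}}{n}\,n^{-j}\le d^{-3}n^{-j}.$$

*Step 2: pairing the non-central nodes.* We have $1\cdot\Pr[K=1]=D\kappa$ and $d\cdot\Pr[K=d]=D(1-\kappa)$. So if one of the $K$ branches is distinguished, the center and the other branches form a branch of height $t+1$, with total weight $D$.

The expected sum of $q$ over the non-central nodes of $V^M$ or $V^W$ is therefore $D\,\mathbb E\sum_{z\in B}q(z)$. Here $B$ is a branch of height $t$ whose root $o$ is joined to the root $o^*$ of an independent branch $B^*$ of height $t+1$. Cutting $B^*$ to height $t$ produces $H$; write $q'$ for $q$ in the cut tree. The two choices for the side of $o$ account for the two halves of $H$. It remains to bound, for each of these two choices,
$$nD\;\mathbb E\sum_{z\in B}|q(z)-q'(z)|.\tag{8}$$

*Step 3: few nodes are affected.* The availability of a node of $B$ to its parent does not depend on the cut. Call $z\in B$ *affected* if the cut changes whether its parent is available to it, where the parent of $o$ is $o^*$. Only affected nodes contribute to (8), and all ancestors in $B$ of an affected node are affected.

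Suppose that $z\neq o$ has parent $y$ and an affected child $z'$. Then $y$ and $z$ list each other, $z$ ranks $y$ above $z'$, and no available child of $z$ is ranked above $z'$. So $z$ is available to $y$. Moreover, $z$ is affected, so $y$ is available to $z$ in one of the two trees. Hence $z$ is the best available child of $y$.

The nodes with affected children thus lie on a single path down from $o$. At most $dt$ nodes are affected, and none is unless $o$ is. By Claim 1 and (4), the expected number of affected nodes is at most $2t\,d^{-11}$.

*Step 4: decoupling.* For $z$ at depth at least $2$ in $B$, let $A_z$ be the event that its grandparent is affected. For the at most $d$ other nodes, let $A_z$ be the event that the cut changes the availability of some grandchild of $o^*$ in $B^*$ to its parent. The latter event has probability at most $2d^2(1-\kappa)^{t-2}\le2d^{-10}$. Consequently,
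$$\mathbb E\sum_{z\in B}\mathbf 1_{A_z}\le d^2\cdot2t\,d^{-11}+d\cdot 2d^{-10}\le4t\,d^{-9}.$$
In both cases $A_z$ holds whenever $z$ is affected, so $|q(z)-q'(z)|\le\mathbf 1_{A_z}\mathbf 1_{C_z}$. Given the shape, $A_z$ does not depend on the labels of $z$ or its neighbors, so it is independent of $C_z$. The two terms (8) therefore total at most
$$2nD\cdot4t\,d^{-9}\cdot d^2n^{-1-j}\le8t\,d^{-6}n^{-j}\le d^{-3}n^{-j}.$$
Adding the error from Step 1 proves the claim. $\square$

**Claim 3.** *The array $x$ in (2) is localized and every $f_v$ is submodular. Its entries lie in $[0,2d/n]$, and $\sum_u x_{vu}\le1-1/d$ for every $v$.*

*Proof.* The array is a linear combination of tree mechanisms, so it is localized. As $f_v$ does not depend on $P_v$, we may evaluate it at a profile in which $v$ lists everybody.

Let $j\in\{1,2\}$. If some member of $J$ does not list $v$, then $q\equiv0$ and $\Delta(x)=0$. Otherwise $\Delta(Z)\ge n^{-j}$: all three terms of $Z$ contribute nonnegatively by (7), the single edge contributes $1/n$ if $j=1$, and the path centered on the side of $v$ contributes $2/n^2$ if $j=2$. Since $\Delta^*\ge0$, Claim 2 gives
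$$\Delta(x)\ge(d^{-1}-d^{-2})\,n^{-j}\ge0.$$
The case $j=1$ is nonnegativity and the case $j=2$ is submodularity.

For $j=1$ we have $\Delta^*\le D/n$ and $\Delta(Z)\le5/n$, which bounds the entries. For $j=0$ we have $\Delta^*\le1$ and $\Delta(Z)\le4$, so that
$$\Delta(x)\le(1-6/d)(1+d^{-2})+4/d\le1-1/d.\qquad\square$$

For a mutual pair $\{v,u\}$, let $S_{vu}$ be the prefix of $P_v$ ending with $u$, and let $\alpha_{vu}=1-x_v(S_{vu};P)$.

**Claim 4.** *There is a lottery over matchings with match probabilities $x$ under which each mutual pair blocks with probability at most $1/d+(\alpha_{vu}+1/d)(\alpha_{uv}+1/d)$.*

*Proof.* Color the agents with $\mathbb Z_d$ so that for every agent $v$, prefix $S$ and color $i$,
$$\Big|\,d\sum_{u\in S\text{ of color }i}x_{vu}-x_v(S;P)\Big|\le\frac1d.$$
Such a coloring exists. We have $\sum_u(d\,x_{vu})^2\le2d^3/n$, so by Hoeffding's inequality a uniformly random coloring violates each of the at most $2n^2d$ nontrivial conditions with probability at most $2e^{-n/d^5}$.

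Draw $r\in\mathbb Z_d$ uniformly. For each $i$, form a submarket of the men of color $i$ and the women of color $i+r$. On it, the matrix $(d\,x_{mw})$ has row and column sums at most $1$. By the Birkhoff–von Neumann theorem it is the mean of a lottery over matchings. Draw from these lotteries independently.

Each pair shares a submarket with probability $1/d$, so the match probabilities are exactly $x$. Given an $r$ for which $v$ and $u$ are in different submarkets, their partners are independent. They miss $S_{vu}$ and $S_{uv}$ with probabilities at most $\alpha_{vu}+1/d$ and $\alpha_{uv}+1/d$, respectively, and the pair blocks only if both miss. $\square$

Claim 4 defines the mechanism at every profile. It is strategyproof by Claim 3 and Lemma 1.

It remains to count blocking pairs. Fix a mutual pair $\{v,u\}$. For a label $a$ of $v$, let $y(a)$ be the integral of $h_t(c,a)$ over the labels $c$ of agents in $S_{vu}$. A center with label $a$ has no available neighbor in $S_{vu}$ with probability
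$$\kappa D\,(1-y(a))+(1-\kappa)\frac Dd\,(1-y(a))^d\le\frac1d+G(y(a)).$$
Let $\eta_{vu}\le1$ be the mean of $G(y(a))$ over the labels $a$ of $v$. Claim 2 with $j=0$ gives $\alpha_{vu}\le\eta_{vu}+8/d$. By Claim 4, the pair blocks with probability at most $\eta_{vu}\eta_{uv}+20/d$.

By (5), $G(y(a))\le h_{t+1}(a,b)$ for every label $b$ of $u$. The same holds with the roles of $v$ and $u$ exchanged, and $h_{t+1}\le h_t$ because $t$ is even. So $\eta_{vu}\eta_{uv}$ is at most the mean of $h_{t+1}(a,b)\,h_t(b,a)$ over the labels $a$ of $v$ and $b$ of $u$. By (6), these means sum over $u$ to at most $n/D$. The expected number of blocking pairs containing $v$ is thus at most $n/D+20n/d\le22n/d$. $\square$

### A.3 Proof of Theorem 3

We construct a random profile at which every strategyproof mechanism has many blocking pairs in expectation. Let $k$ be the least even integer with $2^k>n$, and set $L=k(k+1)$ and $N=2\lfloor n/(2L)\rfloor$.

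**Layers.** Layer $0$ consists of $N/2$ men. Layers $1,\dots,L$ have $N$ agents each, with women in the odd layers and men in the even layers. All other agents submit empty lists. We also name the layers $1,\dots,L$ by $(g,i)$ in lexicographic order, where $1\le g\le k$ and $0\le i\le k$. Layer $0$ is $(0,k)$. We call $g$ the *generation*.

**Classes.** Define a Markov chain $X_0,\dots,X_L$ on states $(j,a)\in\{0,\dots,k\}^2$, starting from $X_0=(0,k/2)$.

- A step into layer $(g,0)$ takes $(j,a)$ to $(a,0)$.
- A step into layer $(g,i)$ with $i\ge1$ takes $(j,a)$ to $(j,a+1)$ with probability $j/k$ (a *success*). Otherwise it leaves the state unchanged.

Each agent of layer $\lambda\ge1$ independently draws a *class* distributed as $(X_{\lambda-1},X_\lambda)$. We call its components the agent's *old* and *new state*. Agents of layer $0$ have new state $X_0$.

Each layer has a *priority order*. Successes come first in odd layers and last in even layers, and remaining ties are broken by name.

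**Types.** Each agent also draws an independent *type* $(r,s)\in\{1,\dots,k\}^2$, with *row* $r$ and *column* $s$. The type is uniform, except that in layer $0$ it is uniform subject to $r\le k/2$. An agent of layer $(g,i)$ with new state $(j,a)$ is *marked* if
$$r\le a,\qquad\text{or}\qquad r>i\ \text{ and }\ s\le j.$$
An agent is *due* if it is marked and in an odd layer, or unmarked and in an even layer. No agent of layer $0$ is due.

**Lists.** A *lower* agent $u$ in layer $\lambda-1$ and an *upper* agent $v$ in layer $\lambda=(g,i)$ are *linked* if the new state of $u$ equals the old state of $v$. Call this state $(j,a)$, and let their types be $(r,s)$ and $(r',s')$, respectively. Define
$$Q=\begin{cases}\frac1k\mathbf 1\{s'=r\}&\text{if }i=0,\\[2pt] \frac1k\mathbf 1\{r'=a+1\}&\text{if }i\ge1,\ r=i,\\[2pt] \mathbf 1\{r'=\pi(r),\ s'=s\}&\text{if }i\ge1,\ r\ne i,\end{cases}$$
where $\pi$ exchanges $i$ and $a+1$. (For $i\ge 1$ we have $a+1\le i$.) As a matrix indexed by the two types, $Q$ is doubly stochastic.

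Independently for each linked pair, draw a fair bit $b_{uv}$. Set $b_{vu}=b_{uv}$ with probability $Q$, and $b_{vu}=1-b_{uv}$ otherwise. Each bit alone is fair whatever the types, and both equal $1$ with probability $Q/2$. Every agent $z$ lists the linked agents $y$ with $b_{zy}=1$. It lists those from the layer below first and then those from the layer above, each in priority order.

**Cells.** Each matrix $Q$ splits into blocks, which are either $1\times1$ with entry $1$ or $k\times k$ with entries $1/k$. A layer $\lambda\ge1$, a linking state and a block determine a *cell*, which consists of the corresponding lower and upper agents. Every agent below layer $L$ is a lower agent of exactly one cell, and every agent above layer $0$ is an upper agent of exactly one cell.

Every mutual pair lies in a cell. Given classes and types, the pairs of a cell are mutual independently with a probability $\rho\in\{\frac12,\frac1{2k}\}$. We have
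$$\sum_{\text{cells}}1/\rho\le L\,(k+1)^2\cdot2k^2=O(k^6).\tag{9}$$

**Claim 5.** *In every cell, the due upper agents precede the other upper agents in priority. Their expected number equals the expected number of lower agents that are not due.*

*Proof.* Consider first a cell with $i\ge1$ and $r=i$. A lower agent is marked if and only if $s\le j$, and an upper agent is marked if and only if its class is a success. Both events have probability $j/k$. In every other cell, the definitions of $Q$ and of the chain show that either all agents on both sides are marked or none is.

For $\lambda\ge2$, the two sides of a cell have the same expected size. For $\lambda=1$, the marked cells have expected size $N/k$ on both sides, and the unmarked cells have no lower agents. The claim follows because adjacent layers have opposite parity. $\square$

Call an agent *wrong* in a matching if it is due but not matched to the layer below, or matched to the layer below but not due. Let $\mathrm{Err}_\lambda$ be the number of wrong agents in layer $\lambda$, so that $\mathrm{Err}_0=0$.

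**Claim 6.** *With probability $1-o(1)$, the following holds for all matchings of mutual pairs simultaneously: if there are $\beta$ blocking pairs, then $\mathrm{Err}_L\le O(k^3)\sqrt\beta+o(N)$.*

*Proof.* By Hoeffding's inequality and a union bound, the following hold in all $O(k^6)$ cells with probability $1-o(1)$.

- The two numbers compared in Claim 5 differ by at most $n^{2/3}$.
- Any set $A$ of lower agents and any set $A'$ of upper agents span at least $\rho|A||A'|-2n^{3/2}$ mutual pairs. (Each of the at most $4^n$ choices fails with probability at most $e^{-8n}$.)

Fix a matching and a cell that contains $\beta'$ blocking pairs. Put $\vartheta=\sqrt{(\beta'+2n^{3/2})/\rho}$. If all mutual pairs in $A\times A'$ block, then $\min(|A|,|A'|)\le\vartheta$.

Let $U$ be the set of upper agents, $B\subseteq U$ those matched downward, and $B^*\subseteq U$ the due ones. Let $F$ be the set of lower agents not matched downward, and $F^*$ the set of lower agents that are not due.

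The partners of $B$ lie in $F$, and the rest of $F$ is single. Every mutual pair between this rest and $U\setminus B$ blocks. Thus $0\le\min(|F|,|U|)-|B|\le\vartheta$. Since $|B^*|\le|U|$, it follows that
$$\big||B|-|B^*|\big|\le\big||F|-|B^*|\big|+\vartheta\le|F\triangle F^*|+n^{2/3}+\vartheta .$$
By Claim 5, every mutual pair between the partners of $B\setminus B^*$ and the set $B^*\setminus B$ blocks as well. So one of $B\setminus B^*$ and $B^*\setminus B$ has size at most $\vartheta$, and
$$|B\triangle B^*|\le|F\triangle F^*|+n^{2/3}+3\vartheta .$$
Summed over the cells between two layers, this bounds $\mathrm{Err}_\lambda-\mathrm{Err}_{\lambda-1}$. Summing over $\lambda$ and applying the Cauchy–Schwarz inequality with (9) gives
$$\mathrm{Err}_L\le O(k^6n^{2/3})+O(k^3)\sqrt{\beta+O(k^6n^{3/2})}.$$
As $k=O(\log n)$ and $N=\Theta(n/k^2)$, the claim follows. $\square$

Now condition on all classes. Call a function of a type *balanced* if all its row averages are equal. For a tree $T$ of linked pairs rooted at $y$, possibly without edges, define
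$$\psi_T(r,s)=\mathbb E\Big[\prod_{e\in T}Q_e\ \Big|\ y\text{ has type }(r,s)\Big].$$

**Claim 7.** *Let $y$ be in generation $g\ge1$, and let $T$ contain $\ell$ agents of layer $0$. Then $\psi_T$ is constant if $\ell<2^{g-1}$, and balanced if $\ell<2^g$.*

*Proof.* We use induction on the size of $T$. The function $\psi_T$ has one factor for each child $z$ of $y$, namely the mean of $Q_{yz}\,\psi_{T_z}$ over the type of $z$, where $T_z$ is the subtree at $z$. Let $\ell_z$ count the layer-$0$ agents of $T_z$. If $\ell<2^g$, then at most one child has $\ell_z\ge2^{g-1}$. It therefore suffices to show that each factor is constant if $\ell_z<2^{g-1}$ and balanced if $\ell_z<2^g$.

- *Suppose $z$ is in generation $g$.* Then $Q$ is doubly stochastic and matches the rows of the two agents bijectively. In either direction, it preserves constant functions and balanced functions.
- *Suppose $z$ is in generation $g+1$.* If $\ell_z<2^g$, then $\psi_{T_z}$ is constant, and so is the factor.
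- *Suppose $z$ is in generation $g-1$.* The factor depends only on the column of $y$, so it is balanced. If $\ell_z<2^{g-1}$, then $g\ge2$, since otherwise $z$ itself would be counted in $\ell_z$. Hence $\psi_{T_z}$ is balanced. The values of the factor are proportional to the row averages of $\psi_{T_z}$, so the factor is constant. $\square$

**Claim 8.** *Under any strategyproof mechanism, $\mathbb E[\mathrm{Err}_L]\ge N/16$.*

*Proof.* Keep the classes fixed, take $v$ in layer $L$, and write the mechanism in the form (1). Consider a tree $T\ni v$.

The order of listed agents is determined by the classes, so $\tau^T$ depends only on the bits on the edges of $T$. The coefficient $c_T$ depends only on the bits $b_{zy}$ with $z\notin T$. Given all types, these two families of bits are independent. The law of the second family does not involve the types in $T$, because for $y\in T$ it contains only one of the two bits of the pair $\{z,y\}$. Hence
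$$\mathbb E[c_T\,\tau^T_{vu}\mid\text{type of }v]=\mathbb E[c_T]\cdot\mathbb E[\tau^T_{vu}\mid\text{type of }v].$$

Given all types, the mean of $\tau^T_{vu}$ is a fixed polynomial in the numbers $Q_e$, for the linked edges $e$ of $T$, and it is affine in each of them. Each monomial corresponds to a forest. The components that do not contain $v$ average to constants. So the probability that $v$ is matched, as a function of its type, is a linear combination of functions $\psi_{T'}$ rooted at $v$. Since $v$ is in generation $k$ and $n<2^k$, Claim 7 shows that this function is balanced.

Thus, given the classes, the event that $v$ is matched is independent of its row. But $v$ is marked exactly if its row is at most $a$, where $(j,a)$ is its new state. So $v$ is wrong with probability at least $\min(\frac ak,1-\frac ak)\ge\frac ak(1-\frac ak)$.

Finally, average over the classes. From the end of one generation to the end of the next, $a$ is replaced by a $\mathrm{Binomial}(k,a/k)$ variable, as in the Wright–Fisher model. This multiplies the mean of $\frac ak(1-\frac ak)$ by $1-\frac1k$. After $k$ generations, the mean is $\frac14(1-\frac1k)^k\ge\frac1{16}$. $\square$

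Let $\beta$ be the number of blocking pairs produced by a strategyproof mechanism at the random profile. Claims 6 and 8, the bound $\mathrm{Err}_L\le N$, and Jensen's inequality give
$$N/16\le O(k^3)\sqrt{\mathbb E\beta}+o(N).$$
Therefore $\mathbb E\beta=\Omega(N^2/k^6)=\Omega(n^2/k^{10})$, and some profile attains at least this average. $\square$

### A.4 Proof of Theorem 4

We use three classical results (see Roth and Sotomayor, 1990, Chapters 2 and 4).

**Fact 1.** *(a) Man-proposing Deferred Acceptance is stable, and it is strategyproof for the men. (b) The same agents are matched in all stable matchings of a market. (c) Adding a man makes no woman worse off under man-proposing Deferred Acceptance.*

**Incentives.** The thinning does not depend on the reports, so by (a) no man can gain. Fix a profile, a woman $w$, and a prefix $S$ of her list. Let $\mathcal E$ be the event that she is matched in the thinned market when she truncates her list to $S$. By (c), $\mathcal E$ is increasing in the set of active men.

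Suppose that some report gives her a partner $m\in S$. The resulting matching remains stable if she lists only $m$. If $\mathcal E$ failed, there would be a stable matching for the list $S$ in which she is single. It would also be stable when she lists only $m$, contradicting (b). Her gain on $S$ is therefore at most the probability that $\mathcal E$ holds while the truthful outcome $\mu$ gives her no partner in $S$.

In that event she is not single in $\mu$, since $\mu$ would then be stable for the list $S$, contradicting (b). So she has a partner $m\notin S$, and the pair $\{m,w\}$ is permitted. Deleting this pair from $\mu$ gives a stable matching of the market in which $m$ is inactive and $w$ lists $S$. By (b), $m$ is *pivotal*: he is active, $\mathcal E$ holds, and $\mathcal E$ fails if he is made inactive.

For $m\notin S$, being pivotal does not depend on whether $\{m,w\}$ is permitted. Given $\theta$, the gain is thus at most
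$$p\sum_m\Pr\nolimits_\theta[m\text{ is pivotal}]=-p\,\frac{d}{d\theta}\Pr\nolimits_\theta[\mathcal E].$$
The equality is the Margulis–Russo formula, obtained by differentiating $\Pr_\theta[\mathcal E]$ as a multi-affine function of the men's activation probabilities. Averaging over $\theta\in[0,\gamma]$ bounds the gain by $p/\gamma=\varepsilon$.

**Deficit.** The expected number of inactive men is at most $\gamma n/2$, and each belongs to at most $n$ blocking pairs. Now fix the set of active men, and let $\beta$ be the number of blocking pairs that involve them. A matching can be the outcome only if none of its blocking pairs with active men is permitted. There are at most $(n+1)^n$ matchings, so $\Pr[\beta\ge y]\le(n+1)^ne^{-py}$. Integrating this tail bound gives
$$\mathbb E\beta\le\frac{n\ln(n+1)+1}{p}\le\frac{5n\ln n}{2p}=\frac52\,\gamma n^2 .$$
The deficit is therefore at most $3\gamma$. $\square$
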